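# Game logic is not finitely axiomatizable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Parikh conjectured in the 1980s that his Hilbert system for game logic is complete. We refute the conjecture, and show that no finite set of sound axiom and rule schemes is complete. The counterexamples are negation-free inequalities with a single least fixed point. They also show that the Kozen–Park axioms are incomplete for flat fixpoint logics over Kripke frames. A second construction shows that these axioms are incomplete for the full probabilistic μ-calculus. Thus completeness of a coalgebraic modal logic does not in general lift to its μ-calculus.

## 1. Introduction

Balan, Kurz and Velebil [BKV] extended Dunn's positive modal logic to all functors that preserve weak pullbacks. They identified the positive fragment with the logic of monotone predicate liftings, and derived its completeness from one-step completeness. Monotone modalities are the ones that support recursion. This leads to a central question of the subject: does completeness survive the addition of fixed points?

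The standard axioms to add are those of Kozen and Park [Ko]:

$$\delta(\mu x.\delta)\to\mu x.\delta,\qquad\qquad \frac{\delta(\psi)\to\psi}{\mu x.\delta\to\psi}.$$

### Previous results

**Full μ-calculi.** Walukiewicz [Wa] proved completeness for the modal μ-calculus. Enqvist, Seifan and Venema [ESV] extended this to coalgebraic logics with a disjunctive basis, and to the monotone μ-calculus.

**Flat logics.** Here fixed points are available only through connectives $\mu x.\delta(x,\vec p)$ with $\delta$ fixpoint-free. Santocanale and Venema [SaV] proved Kozen–Park completeness over Kripke frames under a syntactic restriction on $\delta$, and used extra rules for the general case. Schröder and Venema [ScV] proved a generic coalgebraic theorem, also under a syntactic restriction. They posed its extension to the alternation-free and the full coalgebraic μ-calculus as an open problem.

**Game logic.** Parikh [Par] proposed a system $\mathsf{Par}$ of the same kind and conjectured that it is complete. Completeness is known for the dual-free fragment [Par] and the iteration-free fragment [Pau]. A proof of the conjecture was published in [EHKMV], but it relies on a calculus that Kloibhofer [Kl] showed to be incomplete. This reopened the problem. Abou El Wafa and Platzer [AP] axiomatized a richer language with sabotage operators and derived a complete extension of Parikh's calculus, leaving the conjecture open.

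### New results

The formulas and games of game logic are

$$\varphi::=p\mid\neg\varphi\mid\varphi\vee\varphi\mid\langle\alpha\rangle\varphi,\qquad \alpha::=a\mid\varphi?\mid\alpha;\alpha\mid\alpha\sqcup\alpha\mid\alpha^d\mid\alpha^*.$$

A *neighbourhood model* on a set $S$ interprets letters as subsets of $S$ and atomic games as monotone maps on $\mathcal P(S)$. We use the same symbol for an expression and its value. Then $\langle\alpha\rangle\varphi=\alpha(\varphi)$, the operation $;$ is composition, $\sqcup$ is pointwise union, and

$$\varphi?(x)=\varphi\cap x,\qquad \alpha^d(x)=\neg\alpha(\neg x),\qquad \alpha^*(x)=\mu y.\,x\cup\alpha(y).$$

The axioms of $\mathsf{Par}$ are the tautologies, the defining equivalences for $?,\ ;,\ \sqcup,\ {}^d$, and $\langle\alpha^*\rangle\varphi\leftrightarrow\varphi\vee\langle\alpha\rangle\langle\alpha^*\rangle\varphi$. Its rules are modus ponens and

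$$\frac{\varphi\to\psi}{\langle\alpha\rangle\varphi\to\langle\alpha\rangle\psi},\qquad\qquad\frac{\langle\alpha\rangle\varphi\to\varphi}{\langle\alpha^*\rangle\varphi\to\varphi}.$$

A *scheme* consists of finitely many premises, possibly none, and a conclusion. Its instances arise by substituting formulas for letters and games for atomic games. It is *sound* if, in every neighbourhood model where the premises hold everywhere, the conclusion holds everywhere. Its *width* is the largest number of occurrences of atomic games in a starred subgame. The schemes of $\mathsf{Par}$ have width at most 1.

The *normality axioms* are $\neg\langle a\rangle\bot$ and $\langle a\rangle(\varphi\vee\psi)\to\langle a\rangle\varphi\vee\langle a\rangle\psi$, for atomic $a$ only. They hold in Kripke models.

**Theorem A.** *For every $m\ge3$ there is a formula $\varphi_m$, valid in all neighbourhood models, that is not derivable from $\mathsf{Par}$, the normality axioms and all sound schemes of width at most $m-2$. In particular:*

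1. *Parikh's conjecture is false.*
2. *No finite set of sound schemes axiomatizes game logic.*
3. *No finite set of sound schemes, together with normality, axiomatizes game logic over Kripke models.*

So the completeness theorem for $\mathsf{Par}$ stated in [EHKMV] is false, and Question 4 of [Kl] has a negative answer.

**Theorem B.** *There is a polymodal formula $\gamma(x)$, built from $x,\wedge,\vee$, boxes and diamonds, such that the Kozen–Park system over $\mathbf K$ is incomplete for every flat fixpoint logic containing $\mu x.\gamma$.*

Hence the syntactic restrictions in [SaV, ScV] cannot simply be dropped.

The probabilistic μ-calculus [CKP] is interpreted over Markov chains. For rational $r\in[0,1]$ it has the modality $M_r$, "with next-step probability greater than $r$", and its dual.

**Theorem C.** *The Kozen–Park axioms, together with all instances of all fixpoint-free schemes sound for finite Markov chains, are incomplete for the probabilistic μ-calculus. They fail to refute an unsatisfiable formula that uses only least fixed points.*

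This answers the problem of [ScV] negatively, already for the alternation-free fragment and for a functor that preserves weak pullbacks.

The proofs use only standard facts about fixed points, but several ingredients have precedents. Algebras of finite and cofinite sets are a classical source of modal incompleteness. Tracking rectangles of separated pairs is an idea from monotone circuit complexity [KW]. Our normal form for operators is related to the guarded transformation [Ko]. Defeating finitely many axioms by a large cyclic configuration is familiar from regular algebra [Co].

## 2. The valid formulas

Fix $m\ge3$. Unless stated otherwise, $s,t$ range over $\{1,\dots,m\}$. Write $\alpha\sqcap\beta=(\alpha^d\sqcup\beta^d)^d$, which denotes pointwise intersection. Using atomic games $a_t,b_t$, define

$$\eta_t=a_t^d\,;\bigsqcup_{s\ne t}(\top?\sqcap b_s^d),\qquad\qquad \chi=\mathop{\sqcap}_t\eta_t,$$

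$$\gamma=\bigsqcup_t\Big[\big(a_t\,;\mathop{\sqcap}_{s\ne t}\eta_s\big)\ \sqcap\ \mathop{\sqcap}_{s\ne t}(b_s\,;\chi)\Big].$$

Put $\zeta=\langle\gamma^*\rangle\bot$ and

$$\varphi_m=\neg\big(\zeta\wedge\langle\chi\rangle\zeta\big).$$

**Lemma 1.** *The formula $\varphi_m$ is valid.*

*Proof.* In any neighbourhood model, consider the monotone system

$$v_t=a_t\Big(\bigcap_{s\ne t}\bar v_s\Big),\quad \bar v_t=a_t^d\Big(\bigcup_{s\ne t}(z\cap\bar u_s)\Big),\quad u_t=b_t\Big(\bigcap_s\bar v_s\Big),\quad \bar u_t=b_t^d(z),$$

where $z$ abbreviates $\bigcup_t\big(v_t\cap\bigcap_{s\ne t}u_s\big)$. Call an assignment *consistent* if $v_t\cap\bar v_t=u_t\cap\bar u_t=\emptyset$ for all $t$.

A consistent assignment satisfies $z\cap\bigcap_s\bar v_s=\emptyset$ and $z\cap\bar u_s\subseteq v_s$. So the arguments of $a_t$ and $a_t^d$ are disjoint, as are those of $b_t$ and $b_t^d$. For monotone $f$, disjointness of $x,y$ implies disjointness of $f(x),f^d(y)$. Hence one application of the system preserves consistency. Unions of chains also preserve it, so the least solution is consistent.

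In that solution, $\eta_t(z)=\bar v_t$ and $\gamma(z)=z$. Therefore $\zeta\subseteq z$, and $\zeta\cap\chi(\zeta)\subseteq z\cap\bigcap_s\bar v_s=\emptyset$. ∎

We shall refute $\varphi_m$ in an algebra of finite and cofinite sets. In such an algebra a least fixed point can fail to exist only if its lower approximations grow forever while its upper bounds shrink forever. The next section provides the combinatorics that excludes this for every game.

## 3. Rectangles

Let $K=\{p_0,\dots,p_m,q_0,\dots,q_m\}$, and call its elements *tracks*. For $1\le t\le m$ put

$$P_t=\{p_s:1\le s\le m,\ s\ne t\},\qquad Q_t=\{q_s:0\le s\le m,\ s\ne t\},$$

$$J_t=\{q_t\}\times P_t,\qquad H_t=\{p_0,p_t\}\times Q_t.$$

With $i,j$ ranging over $\{0,\dots,m\}$, define symmetric relations

$$D=\{(p_i,p_j):i\ne j\},\qquad E=D\cup\{(p_i,q_j),(q_j,p_i): i=0\text{ or }i\ne j\}.$$

Both $J_t$ and $H_t$ lie in $E$. Give $p_0$ rank 0, the other $p$-tracks rank 1, and the $q$-tracks rank 2. The rank of a pair is the smaller of its two ranks.

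A *rectangle* is a set $R=S\times T\subseteq K\times K$. Its transpose is $R^\top$. It is *tame* if $R\subseteq E$, and *wild* otherwise. For wild $R$, let $d(R)$ be the least rank of a pair in $R\setminus E$. Define

$$\Phi(R)=\begin{cases}\emptyset& R\subseteq D,\\[2pt] D\cup\bigcup_{J_t\subseteq R}H_t\cup\bigcup_{J_t^\top\subseteq R}H_t^\top& R\text{ tame},\ R\not\subseteq D,\\[2pt] E\cup\{\text{pairs of rank}>d(R)\}&R\text{ wild}.\end{cases}$$

Then $\Phi(R^\top)=\Phi(R)^\top$, and $\Phi(R)\subseteq E$ for tame $R$.

Call the sets $J_t$ and $J_t^\top$ *keys*. If a tame rectangle contains $J_t$, its second factor contains neither $p_t$ nor any $q$-track. Hence **a tame rectangle contains at most one key**.

**Lemma 2.** *Let $R,R',R_1,\dots,R_k$ be rectangles.*

1. *If $R'\subseteq R\cup\Phi(R)$, then $\Phi(R')\subseteq\Phi(R)$.*
2. *If $R'\subseteq R\cup\Phi(R')$, then $\Phi(R')\subseteq\Phi(R)$.*
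3. *If $k\le m-2$ and every $R_j$ lies in $\Psi=\bigcup_i\big(\Phi(R_i)\cup\Phi(R_i)^\top\big)$, then $\Psi=\emptyset$.*

*Proof.* By transposition, it suffices throughout to treat keys of the form $J_t$.

(1) If $R$ is wild, then either $R'$ is tame or $d(R')\ge d(R)$, and the claim follows. If $R\subseteq D$, then $R'\subseteq D$.

In the remaining case both rectangles are tame and $D\subseteq\Phi(R)$. We must show that $J_t\subseteq R'$ implies $J_t\subseteq R$. If not, $J_t$ meets $\Phi(R)$, so $R$ contains a key $J_s^\top$ and $\Phi(R)=D\cup H_s^\top$. The first factor of $R$ then has no $q$-track, so $R\cap J_t=\emptyset$. Thus $J_t\subseteq H_s^\top$, which gives $P_t\subseteq\{p_s\}$. This contradicts $|P_t|\ge2$.

(2) If $R'$ is wild, a pair of least rank in $R'\setminus E$ is outside $\Phi(R')$ and hence in $R$. So $R$ is wild and $d(R)\le d(R')$, which suffices. If $R'$ is tame and $R$ is wild, then $\Phi(R')\subseteq E\subseteq\Phi(R)$.

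Suppose both are tame. If $J_t\subseteq R'$, then $\Phi(R')=D\cup H_t$ is disjoint from $J_t$. So $J_t\subseteq R$ and the claim follows. If $R'$ contains no key, then $\Phi(R')\subseteq D$. In that case either $R'\subseteq D$ and $\Phi(R')=\emptyset$, or a pair of $R'\setminus D$ lies in $R$ and $D\subseteq\Phi(R)$.

(3) A pair of least rank in $\bigcup_jR_j\setminus E$ could not lie in $\Psi$. So all $R_j$ are tame.

Suppose some $R_j$ contains $J_t$. For each $s\ne t$, the pair $(q_t,p_s)$ lies in $\Psi$, which forces some $R_i$ to contain $J_s$ or $J_s^\top$. This requires $m-1$ different rectangles, a contradiction. So no $R_j$ contains a key, and $\Psi\subseteq D$. Then all $R_j\subseteq D$, and $\Psi=\emptyset$. ∎

## 4. The countermodel

Let $W=\mathbb N\times K$. The point $(n,k)$ has *level* $n$ and lies on track $k$. Let $A$ be the countable Boolean algebra of finite and cofinite subsets of $W$. For $U\subseteq W$, let $\operatorname{tr}U$ be the set of tracks on which $U$ is infinite.

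### 4.1 A class of operators closed under the game operations

A *gap* is a pair $X=(x_j,y_j)_{j\in\mathbb N}$ of sequences in $A$ with
$$x_0\subseteq x_1\subseteq\cdots\subseteq y_1\subseteq y_0.$$
Its rectangle is

$$R(X)=\operatorname{tr}\Big(\bigcup_jx_j\Big)\times\operatorname{tr}\Big(W\setminus\bigcap_jy_j\Big).$$

This is empty exactly when $\bigcup x_j$ is finite or $\bigcap y_j$ is cofinite. In particular it is empty for constant gaps.

Monotone operations act on gaps termwise, and we put $\neg X=(\neg y_j,\neg x_j)_j$. We have

$$R(X\cup X'),\ R(X\cap X')\subseteq R(X)\cup R(X'),\qquad R(\neg X)=R(X)^\top.\tag{1}$$

Indeed, for a union the first factor is the union of the two first factors, and the second factor lies in both second factors. Intersections are dual.

Let $\mathcal S$ be the set of monotone maps $\sigma:A\to A$ such that

$$R(\sigma X)\subseteq\Phi(R(X))\quad\text{for every gap }X.$$

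By (1), $\mathcal S$ contains the constant maps and is closed under union, intersection and duals. Let $\mathcal G$ be the lattice of maps generated by $\mathcal S$ and the identity. By distributivity, its members are the maps

$$f(x)=\sigma(x)\cup(x\cap\tau(x)),\qquad\sigma,\tau\in\mathcal S.\tag{2}$$

**Proposition 3.** *The class $\mathcal G$ contains all tests $x\mapsto c\cap x$ with $c\in A$, and is closed under union, duals and composition. For $f\in\mathcal G$ and $x\in A$ there is a least $y\in A$ with $x\cup f(y)\subseteq y$. Writing $f^*(x)$ for it, we have $f^*\in\mathcal G$.*

*Proof.* Tests, unions and duals are immediate.

*Composition.* For $f\in\mathcal G$, (1) and (2) give $R(fX)\subseteq R(X)\cup\Phi(R(X))$. By Lemma 2(1), $\sigma'\circ f\in\mathcal S$ for all $\sigma'\in\mathcal S$. Closure under composition follows from (2).

*Existence of $f^*(x)$.* Write $f$ as in (2). The condition $x\cup f(y)\subseteq y$ is equivalent to $x\cup\sigma(y)\subseteq y$. Call such $y\in A$ closed. The closed sets form a countable family that contains $W$ and is stable under finite intersections. Choose a decreasing sequence $(y_j)$ of closed sets such that every closed set contains some $y_j$.

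Put $x_0=x$ and $x_{j+1}=x_j\cup\sigma(x_j)$. Every closed set contains every $x_j$, so $X=(x_j,y_j)$ is a gap. Since $\bigcup x_j=x\cup\bigcup\sigma(x_j)$ and $y_j\supseteq x\cup\sigma(y_j)$,

$$R(X)\subseteq R(x\cup\sigma X)\subseteq\Phi(R(X)).$$

Lemma 2(2), with $R=\emptyset$, gives $R(X)=\emptyset$. So one of the two sequences is eventually constant, and its final value is the least closed set.

*Membership in $\mathcal G$.* The map $f^*$ is monotone and satisfies $f^*(x)=x\cup\sigma(f^*(x))$. For any gap $X$, therefore,

$$R(f^*X)\subseteq R(X)\cup\Phi(R(f^*X)).$$

By Lemma 2(2), $R(\sigma f^*X)\subseteq\Phi(R(f^*X))\subseteq\Phi(R(X))$. Hence $\sigma\circ f^*\in\mathcal S$, and $f^*\in\mathcal G$. ∎

Every interpretation of letters in $A$ and atomic games in $\mathcal G$ thus extends to all formulas and games. Call a formula *true* if its value is $W$. The axioms of $\mathsf{Par}$ are true, and its rules preserve truth.

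### 4.2 The atomic games

Attach the following data to the games $a_t$ and $b_t$.

| $g$ | $e_g$ | $O_g$ | $I_g$ | $O'_g$ |
|---|---|---|---|---|
| $a_t$ | $q_t$ | $\{p_0,p_t\}$ | $P_t$ | $Q_t$ |
| $b_t$ | $q_0$ | $\{p_0\}\cup P_t$ | $\{p_0\}$ | $\{p_t\}$ |

For $x\in A$, let $(n,k)\in g(x)$ mean the following.

- If $k\in O_g$: the set $x$ contains $(n',e_g)$ for some $n'\ge n$.
- If $k\in O'_g$: we have $n\ge1$, and $x$ meets $\{n-1\}\times I_g$.
- For all other $k$: the set $x$ is cofinite.

Each $g$ maps finite sets to finite sets and cofinite sets to cofinite sets. It preserves $\emptyset$ and binary unions in $A$, so it satisfies the normality axioms. Interpret all other atomic games as the constant map $\emptyset$, and all letters as $\emptyset$.

**Lemma 4.** *The maps $a_t$ and $b_t$ belong to $\mathcal S$.*

*Proof.* Let $g$ be one of them, let $X=(x_j,y_j)$ be a gap, and let $(k,l)\in R(gX)$. All $x_j$ are finite and all $y_j$ are cofinite, since otherwise $R(gX)$ would be empty. Put $S=\operatorname{tr}\bigcup x_j$ and $T=\operatorname{tr}(W\setminus\bigcap y_j)$.

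The sets $g(y_j)$ omit points only on tracks in $O'_g$. So $l\in O'_g$, and the second clause gives $I_g\subseteq T$. Since the $x_j$ are finite, $k\in O_g\cup O'_g$.

If $k\in O_g$, then $e_g\in S$, so $\{e_g\}\times I_g\subseteq R(X)$. For $g=a_t$ this says $J_t\subseteq R(X)$, and $(k,l)\in H_t\subseteq\Phi(R(X))$. For $g=b_t$ it implies $R(X)\not\subseteq D$, and $(k,l)\in D\subseteq\Phi(R(X))$.

If $k\in O'_g$, then some $h\in I_g$ lies in $S$. So $(h,h)\in R(X)\setminus E$. Every track in $O'_g$ has greater rank than $h$, so again $(k,l)\in\Phi(R(X))$. ∎

**Lemma 5.** *The formula $\varphi_m$ is not true under this interpretation.*

*Proof.* For $L\subseteq K$ write $L[n]=\{0,\dots,n-1\}\times L$. By definition,

$$x\supseteq\{e_g\}[n]\ \Rightarrow\ g(x)\supseteq O_g[n],\qquad x\supseteq I_g[n]\ \Rightarrow\ g^d(x)\supseteq O'_g[n+1].$$

Let $P=\{p_0,\dots,p_m\}$, and suppose $z\supseteq P[n]$. Then $z\cap b_s^d(z)\supseteq\{p_s\}[n]$ for every $s$, and so $\eta_t(z)\supseteq Q_t[n+1]$. Consequently

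$$\bigcap_{s\ne t}\eta_s(z)\supseteq\{q_t\}[n+1],\qquad\chi(z)\supseteq\{q_0\}[n+1].$$

The $t$-th disjunct of $\gamma(z)$ therefore contains $\{p_0,p_t\}[n+1]$. Hence $\gamma(z)\supseteq P[n+1]$.

Since $\gamma(\zeta)\subseteq\zeta$, induction on $n$ shows that $\zeta$ and $\chi(\zeta)$ are infinite. Both belong to $A$, so both are cofinite, and they intersect. ∎

Lemmas 1 and 5 already refute Parikh's conjecture.

**Proof of Theorem B.** Take $m=3$. Read $a_t,b_t$ as diamonds and their duals as boxes, so that $\gamma(x)$ and $\chi(x)$ are negation-free modal formulas. With the operators above, $A$ is a normal modal algebra.

Let $\delta(x,\vec p)$ be any modal formula positive in $x$, with parameters valued in $A$. By induction on its negation normal form, it defines a map $f\in\mathcal G$. This map has the least prefixed point $f^*(\emptyset)$. So $A$ satisfies the Kozen–Park axiom and rule for every flat connective. By Lemma 5 it refutes the valid formula $\neg(\mu x.\gamma\wedge\chi(\mu x.\gamma))$. ∎

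## 5. Sound schemes of small width hold in the countermodel

Let $W'=W\times\mathbb N$. A *cylinder* is a set $x\times\mathbb N$ with $x\in A$.

**Proposition 6.** *Interpret finitely many letters in $A$ and finitely many atomic games in $\mathcal G$, arbitrarily. There is a neighbourhood model on $W'$ in which every formula over these symbols of width at most $m-2$ denotes the cylinder over its value in $A$.*

### 5.1 The model

Write each atomic game $g$ in the form (2), using $\sigma_g,\tau_g\in\mathcal S$. Let $\Sigma$ be the finite set of these maps. We extend each $\sigma\in\Sigma$ to $\mathcal P(W')$.

For $U\subseteq W'$, with $x,y$ ranging over $A$, put

$$\sigma^-(U)=\bigcup_{x\times\mathbb N\subseteq U}\sigma(x),\qquad \sigma^+(U)=\bigcap_{U\subseteq y\times\mathbb N}\sigma(y).$$

Both are monotone in $U$, and $\sigma^-(U)\subseteq\sigma^+(U)$. Call $(\sigma,U)$ *critical* if $\sigma^-(U)$ and $W\setminus\sigma^+(U)$ are both infinite.

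Choose an increasing cofinal sequence among the sets $x$ above, and a decreasing coinitial sequence among the sets $y$. They form a gap with rectangle

$$R_U=\operatorname{tr}\{w:\{w\}\times\mathbb N\subseteq U\}\times\operatorname{tr}\{w:(\{w\}\times\mathbb N)\cap U=\emptyset\}.$$

Since $\sigma\in\mathcal S$,

$$\operatorname{tr}\sigma^-(U)\times\operatorname{tr}(W\setminus\sigma^+(U))\subseteq\Phi(R_U).\tag{3}$$

Let $\Theta$ be the countable set of monotone maps $\mathcal P(W')\to\{0,1\}$ of the form "$U$ contains one of $F_1,\dots,F_r$", where $r\ge0$ and the $F_i$ are finite. This set has the following separation property.

> If $\mathcal Y,\mathcal N$ are finite families of sets and no member of $\mathcal Y$ is contained in a member of $\mathcal N$, then some $\theta\in\Theta$ is 1 on $\mathcal Y$ and 0 on $\mathcal N$.

To see this, choose in each member of $\mathcal Y$ a finite subset contained in no member of $\mathcal N$.

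Enumerate $\Theta^\Sigma$ as $(\theta_{\sigma,n})_{\sigma\in\Sigma}$, for $n\in\mathbb N$. Define $\hat\sigma(U)$ by cases.

1. If $\sigma^-(U)$ is finite, let $\hat\sigma(U)=\sigma^-(U)\times\mathbb N$.
2. If $\sigma^-(U)$ is infinite and $\sigma^+(U)$ is cofinite, let $\hat\sigma(U)=\sigma^+(U)\times\mathbb N$.
3. If $(\sigma,U)$ is critical, let $(w,n)\in\hat\sigma(U)$ when either $w\in\sigma^-(U)$, or $w\in\sigma^+(U)$ and $\theta_{\sigma,n}(U)=1$.

In all cases $\hat\sigma(U)$ lies between $\sigma^-(U)\times\mathbb N$ and $\sigma^+(U)\times\mathbb N$. For $U\subseteq V$, this gives $\hat\sigma(U)\subseteq\hat\sigma(V)$ if $U$ is in case 1 or $V$ is in case 2. Otherwise both are in case 3, where the inclusion is clear. So $\hat\sigma$ is monotone.

Also, $\hat\sigma(x\times\mathbb N)=\sigma(x)\times\mathbb N$ for $x\in A$, and $\hat\sigma(U)$ is a cylinder unless $(\sigma,U)$ is critical.

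Interpret letters by their cylinders, and each atomic game by

$$\hat g(U)=\hat\sigma_g(U)\cup(U\cap\hat\tau_g(U)).$$

Write $\hat\alpha$ for the value of a game $\alpha$ in this neighbourhood model.

### 5.2 Small self-supporting families consist of cylinders

For $\mathcal U\subseteq\mathcal P(W')$, let $B(\mathcal U)$ be the Boolean algebra generated by the cylinders and the sets $\hat\sigma(V)$ with $\sigma\in\Sigma$ and $V\in\mathcal U$.

**Lemma 7.** *If $|\mathcal U|\le m-2$ and $\mathcal U\subseteq B(\mathcal U)$, then $B(\mathcal U)$ consists of cylinders.*

*Proof.* Let $U\in\mathcal U$ and $(k,l)\in R_U$. Write $U$ as a Boolean combination of finitely many cylinders and of sets $\hat\sigma(V)$ with $V\in\mathcal U$ and $(\sigma,V)$ critical.

Choose $w$ on track $k$ with $\{w\}\times\mathbb N\subseteq U$, and $w'$ on track $l$ with $\{w'\}\times\mathbb N$ disjoint from $U$. Take their levels so high that:

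- none of the chosen cylinders distinguishes $w$ from $w'$;
- if $w$ or $w'$ lies in one of the finitely many sets $\sigma^-(V)$ or $W\setminus\sigma^+(V)$, with $V\in\mathcal U$, then that set is infinite on the track of that point.

*Claim.* For some $\sigma\in\Sigma$ and $V\in\mathcal U$, one of $w,w'$ lies in $\sigma^-(V)$ and the other lies outside $\sigma^+(V)$.

Suppose not. For each $\sigma$ put

$$\mathcal Y_\sigma=\{V\in\mathcal U:\{w,w'\}\cap\sigma^-(V)\ne\emptyset\},\qquad \mathcal N_\sigma=\{V\in\mathcal U:\{w,w'\}\not\subseteq\sigma^+(V)\}.$$

No member of $\mathcal Y_\sigma$ is contained in a member $V$ of $\mathcal N_\sigma$, for such a $V$ would witness the claim. So there is a single $n$ such that, for every $\sigma$, the map $\theta_{\sigma,n}$ is 1 on $\mathcal Y_\sigma$ and 0 on $\mathcal N_\sigma$.

Consider a critical pair $(\sigma,V)$ with $V\in\mathcal U$. If $V\in\mathcal Y_\sigma$, both $(w,n)$ and $(w',n)$ lie in $\hat\sigma(V)$. If $V\in\mathcal N_\sigma$, neither does. Otherwise, each lies in it exactly when $\theta_{\sigma,n}(V)=1$. So none of the sets from which $U$ is built distinguishes $(w,n)$ from $(w',n)$. But $U$ does. This proves the claim.

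By the claim and (3), $(k,l)\in\Phi(R_V)\cup\Phi(R_V)^\top$ for some $V\in\mathcal U$. Thus Lemma 2(3) applies to the rectangles $R_U$ with $U\in\mathcal U$, and all $\Phi(R_U)$ are empty. By (3), no pair $(\sigma,U)$ with $U\in\mathcal U$ is critical. Hence all generators of $B(\mathcal U)$ are cylinders. ∎

Let $|\alpha|$ be the number of occurrences of atomic games in $\alpha$.

**Lemma 8.** *Suppose all formulas tested in $\alpha$ denote cylinders. For every $U\subseteq W'$ there are a family $\mathcal U$ of at most $|\alpha|$ sets and a map $\ell(Z)=C\cup(C'\cap Z)$, with $C,C'\in B(\mathcal U)$, such that:*

1. *$\mathcal U$ lies in the Boolean algebra generated by $B(\mathcal U)$ and $U$;*
2. *$\hat\alpha(Z)\subseteq\ell(Z)$ for $Z\subseteq U$, and $\hat\alpha(Z)\supseteq\ell(Z)$ for $Z\supseteq U$.*

*In particular, $\hat\alpha(U)=\ell(U)$.*

*Proof.* Maps of the form $\ell$ are closed under union, duals and composition. We use induction on $\alpha$.

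For an atomic game $g$, take $\mathcal U=\{U\}$, $C=\hat\sigma_g(U)$ and $C'=\hat\tau_g(U)$. For a test, take $\mathcal U=\emptyset$ and the test itself.

For $\alpha\sqcup\beta$, take the unions of the two families and of the two maps. For $\alpha^d$, take the data for $\alpha$ at $\neg U$ and dualize the map.

For $\alpha;\beta$, take the data for $\beta$ at $U$ and for $\alpha$ at $\hat\beta(U)=\ell_\beta(U)$. Use the union of the families and the map $\ell_\alpha\circ\ell_\beta$. Condition 2 follows from monotonicity.

For $\alpha^*$, let $V=\widehat{\alpha^*}(U)$, and take the data $\mathcal U,C,C'$ for $\alpha$ at $V$. Then $C\subseteq\hat\alpha(V)\subseteq V$. Keep $\mathcal U$ and put $\ell(Z)=C\cup Z$. If $Z\subseteq U$, then $C\cup Z\subseteq V$, so $\hat\alpha(C\cup Z)\subseteq C\cup Z$ and hence $\widehat{\alpha^*}(Z)\subseteq C\cup Z$. If $Z\supseteq U$, then $\widehat{\alpha^*}(Z)\supseteq V\cup Z\supseteq C\cup Z$. This proves condition 2. It also shows $V=C\cup U$, which gives condition 1. ∎

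**Proof of Proposition 6.** We show by simultaneous induction on expressions of width at most $m-2$ that formulas denote the correct cylinders and that $\hat\alpha(x\times\mathbb N)=\alpha(x)\times\mathbb N$ for all $x\in A$. Only iteration needs an argument.

Apply Lemma 8 to $\alpha^*$ at the cylinder $U=x\times\mathbb N$. It gives a family with $|\mathcal U|\le m-2$, $\mathcal U\subseteq B(\mathcal U)$ and $\widehat{\alpha^*}(U)\in B(\mathcal U)$. By Lemma 7, $\widehat{\alpha^*}(U)$ is a cylinder. It is therefore the least cylinder $Z$ with $U\cup\hat\alpha(Z)\subseteq Z$. By the induction hypothesis for $\alpha$, this is $\alpha^*(x)\times\mathbb N$. ∎

**Proof of Theorem A.** Use the interpretation of Section 4.2. Consider an instance, with true premises, of a sound scheme of width at most $m-2$. Interpret the symbols of the scheme by the values of the expressions substituted for them.

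In the model given by Proposition 6, the premises of the scheme hold everywhere. By soundness, so does its conclusion. Hence the conclusion of the instance is true in $A$.

The interpretation also satisfies $\mathsf{Par}$ and normality, so every derivable formula is true. The formula $\varphi_m$ is valid by Lemma 1, and is not true by Lemma 5. ∎

## 6. The probabilistic μ-calculus

We now prove Theorem C. The notation of this section is independent of the previous ones. Indices range over $\{1,\dots,6\}$.

### 6.1 An unsatisfiable formula

Let $L_1\psi=\neg M_0\neg\psi$, meaning "with probability 1". Take letters $s,e_i,c_i$ and variables $x_1,\dots,x_6$. Put

$$H^+=\bigwedge_{h\le3}M_{1/3}x_h,\qquad H^-=\bigwedge_{h>3}M_{1/3}x_h,$$

$$Y_i=(s\wedge e_i)\vee\big(\neg s\wedge M_0(c_i\wedge H^+)\big),$$

$$N_i=(s\wedge\neg e_i)\vee\big(\neg s\wedge L_1(\neg c_i\vee H^-)\big),$$

$$F_i=Y_i\wedge\bigvee_{j\ne i}\ \bigwedge_{l\notin\{i,j\}}N_l.$$

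By Bekič's principle, the least solution of the system $x_i=F_i$ is expressed by formulas $\xi_1,\dots,\xi_6$ with nested least fixed points.

In a Markov chain, suppose no state belongs to three of the sets $x_h$. Their six next-step probabilities then sum to at most 2, so $H^+$ and $H^-$ are disjoint. Hence $Y_i$ and $N_i$ are disjoint for every $i$. A state in some $F_i$ lies in four of the $N_l$, so it lies in at most two of the $F_l$.

The property "no state lies in three of the sets" is thus preserved by the system. It is also preserved by unions of chains. Therefore $\xi_1\wedge\xi_2\wedge\xi_3$ is unsatisfiable.

### 6.2 A measure with few rational values

Let $K$ be the set of two-element subsets of $\{1,\dots,6\}$. Let $W=\mathbb N\times K$, let $A$ be its finite–cofinite algebra, and put $S_i=\{(n,k):i\in k\}$. Call the six points $(0,k)$ with $k\subseteq\{1,2,3\}$ or $k\subseteq\{4,5,6\}$ *special*.

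**Lemma 9.** *There are probability distributions $\lambda$ on $W$ with full support, arbitrarily close in total variation to the uniform distribution on the special points, such that $\lambda(S_i)=1/3$ for all $i$ and the only sets of rational measure are $\emptyset$, $W$, the $S_i$ and their complements.*

*Proof.* The incidence matrix of the special points and the sets $S_i$ is that of two triangles, so it is invertible. For each $U\subseteq W$ there are thus unique rationals $r_i$ such that
$$d_U=1_U-\sum_ir_i1_{S_i}$$
vanishes at the special points. The $r_i$ depend only on which special points lie in $U$. So all the functions $d_U$ take values in one finite set $C\subseteq\mathbb Q$.

For a large integer $N$, the set $V=\{\sum_{j\ge1}d_jN^{-j}:d_j\in C\}$ is Lebesgue null, and such a sum vanishes only if every $d_j$ does. The set $\{r/v:r\in\mathbb Q,\ v\in V\setminus\{0\}\}$ is then also null. Choose a small $\delta>0$ outside it.

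Enumerate the non-special points as $w_1,w_2,\dots$ and put $\lambda(w_j)=\delta N^{-j}$. The equations $\lambda(S_i)=1/3$ determine the special masses, which tend to $1/6$ as $\delta\to0$. The total mass is 1 because $\sum_i1_{S_i}=2$. For every $U$,

$$\lambda(U)=\tfrac13\sum_ir_i+\delta\sum_jd_U(w_j)N^{-j}.$$

If this is rational, then $d_U=0$, so $r_i+r_j\in\{0,1\}$ for all $i\ne j$. The $r_i$ then take at most two values, which differ by 1. These cannot both occur twice, since two sums would differ by 2. So at least five of the $r_i$ share a value, which is $0$ or $1/2$. This leaves exactly the listed sets. ∎

Let $\rho^+$ be the signed measure giving mass $1/12$ to each special point with $k\subseteq\{1,2,3\}$, and $-5/12$ to each other special point. Define $\rho^-$ by exchanging the two triangles. Then $\rho^\pm(W)=-1$. Moreover, $\rho^+(S_h)$ is $1/6$ for $h\le3$ and $-5/6$ for $h>3$, and the reverse holds for $\rho^-$.

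Let $\varepsilon_n$ be 7 times the $\lambda$-measure of the points of level at least $\max(n,1)$. Then $\varepsilon_n>0$ and $\varepsilon_n\to0$. For $w=(n,k)$ put

$$\kappa^i_w=\begin{cases}\lambda+\varepsilon_n\rho^+&i\in k,\\ \lambda+\varepsilon_n\rho^-&i\notin k.\end{cases}$$

Choose $\lambda$ so close to the uniform distribution on the special points that all these measures are nonnegative. Define a finitely additive probability $\pi^i_w$ on $A$ by

$$\pi^i_w(x)=\begin{cases}\kappa^i_w(x)&x\text{ finite},\\ \kappa^i_w(x)+\varepsilon_n&x\text{ cofinite}.\end{cases}$$

For $x\in A$, let $M^i_r(x)=\{w:\pi^i_w(x)>r\}$.

**Lemma 10.** *Each $M^i_r$ maps $A$ into $A$ and extends to a monotone map $\mathcal P(W)\to A$.*

*Proof.* For $x=\emptyset$ or $x=W$, the value is $\emptyset$ or $W$. For any other $x\in A$, the numbers $\pi^i_w(x)$ tend to the irrational number $\lambda(x)$ as the level of $w$ grows. So $M^i_r(x)\in A$.

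For $U\subseteq W$, let $M^-(U)$ be the union of the sets $M^i_r(x)$ with $x\in A$ and $x\subseteq U$. Let $M^+(U)$ be the intersection of the sets $M^i_r(y)$ with $y\in A$ and $y\supseteq U$. We claim that $M^-(U)$ is finite or $M^+(U)$ is cofinite.

This is clear for $U\in A$. For $U\notin A$, the sets $x$ are finite and the sets $y$ are cofinite. Writing $w=(n,k)$, we get

$$M^-(U)\subseteq\{w:\kappa^i_w(U)>r\},\qquad M^+(U)\supseteq\{w:\kappa^i_w(U)+\varepsilon_n>r\}.$$

If $\lambda(U)<r$, then $M^-(U)$ is finite. If $\lambda(U)>r$, then $M^+(U)$ is cofinite. If $\lambda(U)=r$, Lemma 9 leaves two cases. For $U=S_h$ we have $\rho^\pm(U)+1>0$, so $M^+(U)=W$. For $U=W\setminus S_h$ we have $\rho^\pm(U)<0$, so $M^-(U)=\emptyset$. This proves the claim.

Now send $U$ to $M^-(U)$ if that set is finite, and to $M^+(U)$ otherwise. This is a monotone extension with values in $A$. ∎

**Lemma 11.** *Let a term be built from variables, constants in $A$, $\cup,\cap,\mu,\nu$ and monotone maps $\mathcal P(W)\to A$. Evaluated in $\mathcal P(W)$ at arguments from $A$, it has its value in $A$.*

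*Proof.* We show that every term function lies in the lattice generated by the projections and the monotone $A$-valued maps. Only fixed points need an argument.

By induction and distributivity, write the body as $\sigma(x,\vec y)\cup(x\cap\tau(x,\vec y))$, where $\sigma,\tau$ are lattice combinations of monotone $A$-valued maps and the projections $\vec y$.

If $v=v(\vec y)$ is the least fixed point, then $\sigma(v,\vec y)$ is a prefixed point contained in $v$, so it equals $v$. If $v$ is the greatest fixed point, then $\sigma(v,\vec y)\cup\tau(v,\vec y)$ is a postfixed point containing $v$, so it equals $v$. Since $v$ is monotone in $\vec y$, both expressions have the required form. ∎

### 6.3 Proof of Theorem C

Take the state set $W\times\{0,\dots,6\}$ with its field of subsets $A^7$. From $(w,0)$, move uniformly to the six states $(w,i)$. From $(w,i)$ with $i\ge1$, use $\pi^i_w$ on the copy $W\times\{0\}$.

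For a tuple $(z_0,\dots,z_6)\in A^7$, component 0 of $M_r(z_0,\dots,z_6)$ is a lattice polynomial in $z_1,\dots,z_6$. Component $i\ge1$ is $M^i_r(z_0)$. Extend $M_r$ to $\mathcal P(W)^7$ by Lemma 10, and evaluate all formulas in this complete lattice.

*The proof system is sound for this interpretation.* The Kozen–Park axiom and rule hold because the fixed points are genuine ones. By Bekič's principle, each component of a formula in negation normal form is a term as in Lemma 11. So, with letters valued in $A^7$, every formula has its value in $A^7$.

Now consider an instance of a fixpoint-free scheme that is sound for finite Markov chains. The values of the instantiated subformulas of the scheme generate a finite subalgebra of $A^7$. Choose a state in each atom of this subalgebra, and restrict its probability to the atoms. This gives a finite Markov chain on the atoms. By induction, each subformula of the scheme holds at exactly the atoms contained in its value. Hence the instance preserves truth at all states.

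*The formula $\xi_1\wedge\xi_2\wedge\xi_3$ holds somewhere.* Let $s$ hold at the states of level 0, let $e_i$ hold at the states $((0,k),0)$ with $i\in k$, and let $c_i=W\times\{i\}$. We show by induction on the level of $w=(n,k)$ that $(w,0)\in\xi_i$ for every $i\in k$.

Evaluate $Y_l,N_l,H^\pm$ at $\vec x=\vec\xi$. It suffices to show that $(w,0)$ lies in $Y_l$ for $l\in k$, and in $N_l$ for $l\notin k$. For $n=0$ this holds by the choice of letters.

Let $n\ge1$. By induction, copy 0 of $\xi_h$ contains the set $S_h^{<n}$ of points of $S_h$ below level $n$. If $l\in k$ and $h\le3$, or if $l\notin k$ and $h>3$, then

$$\pi^l_w(S_h^{<n})\ge\frac13-\frac{\varepsilon_n}7+\frac{\varepsilon_n}6>\frac13.$$

So $(w,l)\in H^+$ for $l\in k$, and $(w,l)\in H^-$ for $l\notin k$. This gives the required memberships in $Y_l$ and $N_l$.

Copy 0 of each $\xi_i$ is therefore infinite. It belongs to $A$, so it is cofinite. Hence $\xi_1\cap\xi_2\cap\xi_3\ne\emptyset$, and the valid formula $\neg(\xi_1\wedge\xi_2\wedge\xi_3)$ is not derivable. ∎

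## 7. Scope

Theorem A concerns schemes in Parikh's language that preserve truth in each model, as Parikh's own rules do. It does not exclude calculi with side conditions, merely admissible rules, cyclic proofs or auxiliary connectives. Theorem C concerns the standard threshold modalities. It leaves open the language with all monotone linear inequalities between probabilities.
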